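\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Brnr}{\Br_{\mathrm{nr}}}
\newcommand{\Brb}{\overline{\Br}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
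\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[The class formula for classifying stacks]{Failure of the class formula for the classifying stack of a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the open orbit in the space of $2\times2\times2$ tensors to construct an invariant of degree 3 for a central quotient $G$ of $\SL_2^{15}$. We deduce that the class of $BG$ in the Grothendieck ring of complex stacks is not the inverse of the class of $G$.
\end{abstract}

\maketitle

Ekedahl \cite{Ek1} developed the Grothendieck ring of algebraic stacks, in which every linear algebraic group $G$ has a class $\{G\}$ and its classifying stack has a class $\{BG\}$. For connected $G$, Lang's theorem suggests the \emph{class formula}
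\[
\{BG\}=\{G\}^{-1}.
\]
It has been an open question whether this holds for all connected groups over an algebraically closed field, see \cite{BD}, \cite{Bergh}, \cite{PT}, and \cite{Scavia}. We show here that it does not. One step resembles Garibaldi and Qu\'eguiner-Mathieu's work \cite{GQ} on involutions of degree 12: one twists a projective representation that has an open orbit, picks a rational point in that orbit, and reads off a quadratic extension from it. We do this for the representations $\C^2\ot\C^2\ot\C^2$ of our group. (The half-spin representation used in \cite{GQ} restricts to a sum of four of these on $\SL_2^6$.)

The previous results are as follows. The formula is elementary for special groups, and for split semisimple groups it holds after passing to motives with rational coefficients \cite{BD}. It was proved for $\PGL_2$ and $\PGL_3$ by Bergh \cite{Bergh}, for $\SO_n$ by Dhillon--Young \cite{DY} and Talpo--Vistoli \cite{TV}, and for $G_2$, $\Spin_7$, and $\Spin_8$ by Pirisi--Talpo \cite{PT}, who expect it to fail for large spin groups. Scavia \cite{Scavia} found a counterexample that is a non-split torus over a non-closed field. For finite groups the expected value is $\{BG\}=1$, and Ekedahl \cite{Ek2} showed that the unramified Brauer group is an obstruction. That obstruction vanishes for connected groups by Bogomolov \cite{Bog}. To our knowledge, no split connected counterexample was known over any field. Theorem \ref{main} below provides one, a semisimple group of dimension 45, and it works over every field of characteristic zero (Corollary \ref{char0}).

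\smallskip
There are three sections. In the first, we describe the torsors and use the open orbit to attach symbols of degree 3 to them. In the second, we determine all compatible families of residues along the boundary of a compactified classifying variety. In the third, we convert this into a statement about torsion in integral cohomology, which is what Ekedahl's invariants measure.

In geometric terms, the mechanism is this. A certain sum of seven symbols is ramified along the boundary, but each of its residues is an \emph{unramified} Brauer class. As a result, the torsion in $H^5$ of the compactification is strictly smaller than the torsion in $H^3$ of its boundary components. The class formula would force the two to have the same order.

\subsection*{Global conventions}
Varieties are over $\C$ and fields contain $\C$. When we speak of valuations or unramified classes, fields are finitely generated and valuations are divisorial. We trivialize the roots of unity and put $H^n(K)=H^n(K,\Q/\Z)$, so $H^2(K)=\Br(K)$. For $m\in\Q/\Z$ we have symbols $m\{a_1,\dots,a_n\}\in H^n(K)$, and we write $(a_1,\dots,a_n)$ for the one with $m=\frac12$. As $-1$ is a square, $(a,a)=0$ and the Witt ring of $K$ is killed by 2. The residue at a valuation $v$ is written $\partial_v$.

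The subgroup $\Brnr(K)$ of classes with no residues is the Brauer group of any smooth projective model of $K$. It is zero if $K$ is rational over $\C$ and finite if $K$ is unirational. We put $\Brb(K)=\Br(K)/\Brnr(K)$. This is a functor of $K$, and purely transcendental extensions induce injections on it. See \cite{CT} for these facts.

\section{Quaternionic maps and their invariants}

\begin{para}\label{groups}
Put $U=\F_2^4$, $S=U\setminus\{0\}$, and $\mu=\Hom(U,\F_2)$. We call the 2-dimensional subspaces of $U$ \emph{lines}. Embed $\mu$ in the center of $\SL_2^S$ by $\ell\mapsto((-1)^{\ell(u)})_{u\in S}$, and set
\[
G=\SL_2^S/\mu\quad\text{and}\quad H=\GL_2^S/\mu.
\]
The counterexample is $G$, but it is more convenient to work with $H$.

The center of $H$ is a split torus with character group $\{x\in\Z^S\mid\sum x_uu=0\}$, and the quotient by it is $\PGL_2^S$. By Hilbert 90, an $H$-torsor over $K$ is determined by its family of quaternion algebras $(Q_u)_{u\in S}$. A family occurs if and only if $\sum x_u[Q_u]=0$ for all such $x$. Hence $H^1(K,H)$ is the set of homomorphisms $\alpha\colon U\to\Br(K)$ all of whose values have index at most 2. We call these \emph{quaternionic maps}, after the quaternionic subgroups of \cite{QT}. We write $n_u$ for the norm form of $Q_u$.
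\end{para}

The next lemma is Albert's common slot theorem, proved by an open orbit argument similar to that of \cite{GQ}.

\begin{lem}\label{cube}
Let $\alpha$ be a quaternionic map over $K$ and let $\{0,u,u',u''\}$ be a line. There are $a,b,c\in K^\times$ with $\alpha(u)=(a,b)$ and $\alpha(u')=(a,c)$. For any such $a,b,c$, the form $n_u+n_{u'}+n_{u''}$ is Witt equivalent to $\langle\!\langle a,b,c\rangle\!\rangle$.
\end{lem}

\begin{proof}
Since $u+u'+u''=0$, the tensor product of the three corresponding natural representations of $\GL_2^S$ is trivial on $\mu$. So it is a representation of $H$. The tensor $e_1^{\ot3}+e_2^{\ot3}$ spans a point of an open orbit in its projective space, and it is a sum of two decomposable tensors in only one way.

Twisting by $\alpha$ gives a $K$-vector space. As $K$ is infinite, the open orbit has a $K$-point. Its two decomposable summands are defined over a quadratic \'etale algebra $K[\sqrt a]$, and they give points on the conics of $Q_u$, $Q_{u'}$, and $Q_{u''}$. This proves the first claim. For the second, $\alpha(u'')=(a,bc)$, so the sum of the three forms is $\langle\!\langle a\rangle\!\rangle\ot\langle1,b,1,c,1,bc\rangle$, and $\langle1,1\rangle$ is hyperbolic.
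\end{proof}

\begin{para}\label{invts}
Let $P\subseteq U$ be a subspace of dimension at least 2, and fix a nonzero $u_0\in P$. An odd number of lines $\lambda\subseteq P$ contain $u_0$, and every other nonzero element of $P$ lies on exactly one of them. By Lemma \ref{cube}, $\sum_{u\in P\cap S}n_u$ lies in $I^3K$. Its Arason invariant
\begin{equation}\label{fP}
f_P(\alpha):=e_3\Bigl(\sum_{u\in P\cap S}n_u\Bigr)=\sum_{u_0\in\lambda\subseteq P}f_\lambda(\alpha)\in H^3(K)
\end{equation}
is a sum of symbols $(a,b,c)$, one for each of these lines. If $\alpha$ is not injective on $P$, then each non-hyperbolic $n_u$ occurs an even number of times, so $f_P(\alpha)=0$.

For $\dim P=3$, this is the invariant $f_3$ of \cite{QT}. Invariants of this shape were also studied by Baek \cite{Baek} and Merkurjev \cite{Mer}.
\end{para}

\begin{eg}\label{rank3}
For $p,q,r\in\Hom(U,\F_2)$, define over $\C(t,y,z)$
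\[
\alpha_{p,q,r}(u)=p(u)\,(t,y)+q(u)\,(t,z)+r(u)\,(y,z).
\]
All elements of $\wedge^2\F_2^3$ are decomposable, so this map is quaternionic. Two independent elements of $\wedge^2\F_2^3$ have the form $a\wedge b$ and $a\wedge c$ for a basis $a,b,c$. So \eqref{fP} shows that $f_P(\alpha_{p,q,r})$ equals $(t,y,z)$ if $p,q,r$ span the dual of $P$, and is zero otherwise. In particular, $f_U(\alpha_{p,q,r})=0$.
\end{eg}

\begin{para}\label{pairs}
Let $N$ be a subspace of $U$. An \emph{$N$-pair} $(\chi,\alpha)$ over a field $\kappa$ consists of a homomorphism $\chi\colon U/N\to\kappa^\times/\kappa^{\times2}$ and a quaternionic map $\alpha$ such that $\kappa(\sqrt{\chi(u)})$ splits $\alpha(u)$ for all $u\notin N$. For such $u$ we may write $\alpha(u)=(\chi(u),c_u)$. Therefore
\[
\alpha_t(u):=\alpha(u)+(t,\chi(u))
\]
defines a quaternionic map over $\kappa(t)$. Locally, every quaternionic map has this form:
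\end{para}

\begin{lem}\label{local}
Let $\gamma$ be a quaternionic map over $K$, and let $v$ be a valuation of $K$ with residue field $\kappa$. There are an $N$-pair $(\chi,\alpha)$ over $\kappa$, with $\chi$ injective on $U/N$, and a finite subextension $K'$ of the henselization of $K$ with the following properties: $K'$ contains $\kappa(t)$, with $t$ a uniformizer, and $\gamma=\alpha_t$ over $K'$.
\end{lem}

\begin{proof}
Choose a uniformizer $t$ and a coefficient field $\kappa$ in the henselization. There we can write uniquely $\gamma(u)=\alpha(u)+(t,\chi(u))$ with $\alpha(u)$ and $\chi(u)$ defined over $\kappa$. The index of $\gamma(u)$ is the product of $[\kappa(\sqrt{\chi(u)}):\kappa]$ and the index of $\alpha(u)$ over $\kappa(\sqrt{\chi(u)})$. So $(\chi,\alpha)$ is an $N$-pair for $N=\ker\chi$. All the data descend to a finite subextension.
\end{proof}

\begin{lem}\label{generic}
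For each $N$, there is an $N$-pair $(\chi,\alpha)$ over a field $\kappa_N$ such that:
\begin{enumerate}
\item $\alpha$ is injective, and $\chi$ sends a basis of $U/N$ to algebraically independent elements $x_1,\dots,x_n$.
\item The kernel of $\Br(\kappa_N)\to\Br(\kappa_N')$ is $\alpha(U)$, for some extension $\kappa_N'$ of $\kappa_N$ that is rational over $\C$.
\item Every $N$-pair over a field $\kappa$ becomes the image of $(\chi,\alpha)$ under an embedding of $\kappa_N$ in a purely transcendental extension of $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K_0$ be generated over $\C$ by indeterminates $x_1,\dots,x_n$, $c_u$ for $u\notin N$, and $a_u,b_u$ for $u\in N\cap S$. Define $\chi$ as in (1). Put $q_u=(\chi(u),c_u)$ for $u\notin N$, and $q_u=(a_u,b_u)$ for $u\in N\cap S$. Taking residues shows that the $q_u$ are linearly independent over $\F_2$.

Let $\kappa_N$ be the function field of the product, over all lines $\{0,u,u',u''\}$, of Severi--Brauer varieties for $q_u+q_{u'}+q_{u''}$. Over $\kappa_N$, the rule $\alpha(u)=q_u$ is additive. By Amitsur's theorem \cite[\S5.4]{GS}, the kernel of $\Br(K_0)\to\Br(\kappa_N)$ is generated by these triple sums. They all vanish under $q_u\mapsto u$, so $\alpha$ is injective.

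For (2), adjoin to $\kappa_N$ the function fields of the conics of all the $q_u$, and use Amitsur's theorem again. Adjoining these conics to $K_0$ gives a rational field, since their equations can be solved for $c_u$ and $b_u$. Over that field the Severi--Brauer varieties become rational. So $\kappa_N'$ is rational.

For (3), present the given pair by elements $x_i,c_u,a_u,b_u$ of $\kappa^\times$, and multiply each of them by the square of a new indeterminate. This embeds $K_0$ in a purely transcendental extension of $\kappa$, over which the Severi--Brauer varieties are rational.
\end{proof}

The following computation contains the phenomenon we will exploit. Part (2) is an argument of the type introduced by Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. That $f_U$ ramifies somewhere is in line with Merkurjev's theorem \cite{Mer} on unramified invariants of groups of type $A$.

\begin{lem}\label{residue}
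Let $(\chi,\alpha)$ be an $N$-pair over $\kappa$.
\begin{enumerate}
\item If $N=\{0,u_0\}$ with $u_0\ne0$, then the residue of $f_U(\alpha_t)$ at $t=0$ is $\alpha(u_0)$.
\item If the image of $\chi$ has order at least $8$, then $\alpha(N)\subseteq\Brnr(\kappa)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a line $\lambda=\{0,u_0,u,u'\}$ we have $\chi(u)=\chi(u')$, so
\[
f_\lambda(\alpha_t)=(\chi(u),tc_u,tc_{u'})=(\chi(u),tc_u,c_uc_{u'}).
\]
Its residue is $(\chi(u),c_uc_{u'})=\alpha(u_0)$. There are seven such lines, and we conclude by \eqref{fP}.

(2) For $w\in N$ and $u\notin N$, the class $\alpha(w)=\alpha(u)+\alpha(u+w)$ is split by $\sqrt{\chi(u)}$. Given a valuation of $\kappa$, we can find units $c,c'$ representing independent elements of the image of $\chi$. Each of $\sqrt c$, $\sqrt{c'}$, $\sqrt{cc'}$ splits $\alpha(w)$. So the residue of $\alpha(w)$ lies in each of the three groups generated by $(\bar c)$, by $(\bar c')$, and by $(\bar c)+(\bar c')$. These groups have zero intersection.
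\end{proof}

\section{Residues along the boundary}

For a smooth variety $Y$, let $\sH^n$ be the Zariski sheaf associated with $H^n(-,\Q/\Z)$. By Bloch and Ogus \cite{BO}, it is resolved by the Gersten complex. In particular, its sections are the classes in $H^n(\C(Y))$ with no residues along divisors of $Y$, and they can be pulled back along any morphism. The Gersten complex is covariant for proper morphisms \cite{Rost}.

\begin{para}\label{families}
Let $Y$ be a dense open subset of a smooth projective variety $Z$. A \emph{residue family} on $(Z,Y)$ is a 1-cocycle of the Gersten complex of $\sH^3$ that is supported outside $Y$. That is, it is a family of classes $\rho_E\in\Br(\C(E))$, indexed by the prime divisors $E\subseteq Z\setminus Y$, whose residues add up to zero at each point of codimension 2. These families form a group $R(Z,Y)$, and there is an exact sequence
\begin{equation}\label{exact}
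H^0(Y,\sH^3)\xrightarrow{\ \partial\ }R(Z,Y)\longrightarrow H^1(Z,\sH^3)\longrightarrow H^1(Y,\sH^3).
\end{equation}

A residue family $\rho$ can be evaluated at a point $y\in Y(K)$ and a valuation $v$ of $K$, say with residue field $\kappa$. Let $z\in Z$ be the point to which $y$ specializes. As the Gersten complex is locally exact, there are a neighborhood $\Omega$ of $z$ and a section $s\in H^0(\Omega\cap Y,\sH^3)$ whose residues on $\Omega$ are the $\rho_E$. It is unique up to a section defined near $z$. So
\[
\rho(y,v):=\partial_v(y^*s)\in\Br(\kappa)
\]
is well defined. We write $\rb(y,v)$ for its image in $\Brb(\kappa)$. If $v'$ extends $v$ with ramification index $e$ and residue field $\kappa'$, then
\begin{equation}\label{basechange}
\rho(y,v')=e\cdot\rho(y,v)_{\kappa'}.
\end{equation}
By pulling back the local sections $s$, we can pull back residue families along morphisms of pairs $(Z,Y)$. This is compatible with evaluation.
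\end{para}

\begin{lem}\label{single}
Let $E\subseteq Z\setminus Y$ be a smooth prime divisor, and view $\theta\in\Br(E)$ as a residue family $\rho$ concentrated on $E$. In the notation of \ref{families}, $\rho(y,v)$ is zero if $z\notin E$. Otherwise it is an integer multiple, independent of $\theta$, of the pullback of $\theta$ to $\kappa$. In particular, $\rb(y,v)=0$.
\end{lem}

\begin{proof}
If $z\notin E$, take $s=0$. Otherwise, let $h$ be a local equation for $E$ at $z$. On the henselization of $Z$ at $z$, the class $\theta$ extends to a class $\tilde\theta$, and $s-\{h\}\cup\tilde\theta$ has no residues. The henselized valuation ring of $v$ maps to this local scheme. Therefore $\partial_v(y^*s)=v(y^*h)\cdot\theta_\kappa$. This class is unramified because $E$ is projective.
\end{proof}

\begin{lem}\label{functorial}
Let $(Z,Y)$ and $(Z',Y')$ be as in \ref{families}, and let $\phi\colon Y\to Y'$ be a morphism. For each $\rho'\in R(Z',Y')$, there is some $\rho\in R(Z,Y)$ such that $\rb(y,v)=\rb'(\phi(y),v)$ for all $y$ and $v$.
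\end{lem}

\begin{proof}
By Hironaka, $\phi$ extends to a morphism to $Z'$ after a sequence of blow-ups of $Z$ along smooth connected centers outside $Y$. On the last blow-up we can pull back $\rho'$. It remains to descend along a single blow-up $\pi\colon Z_1\to Z_0$.

For $\rho_1\in R(Z_1,Y)$, the family $\rho_1-\pi^*\pi_*\rho_1$ is concentrated on the exceptional divisor $E$. The cocycle condition says that it lies in $\Br(E)$. By Lemma \ref{single}, $\rho_1$ and $\pi_*\rho_1$ have the same values in $\Brb$.
\end{proof}

\begin{para}\label{X}
Following Totaro \cite{Tot}, fix a representation $V$ of $H$ and an open subset $V^\circ$, with complement of codimension at least 6, that is an $H$-torsor over a smooth quasi-projective variety $X$. Fix a smooth projective compactification $\Xb$ whose boundary is a divisor with simple normal crossings, with components $D_i$.

Each $x\in X(K)$ determines a quaternionic map over $K$, and every quaternionic map arises in this way. Each invariant $f_P$ is given by a section of $\sH^3$ on $X$, whose pullback along $x$ is the value of $f_P$ on that map \cite[Part 1, App.~C]{GMS}. So we have residue families $\partial f_P\in R(\Xb,X)$.

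For the next two lemmas and the first proposition, fix $\rho\in R(\Xb,X)$.
\end{para}

\begin{lem}\label{torsor}
The class $\rb(x,v)$ depends only on $v$ and on the quaternionic map determined by $x$.
\end{lem}

\begin{proof}
Two points $x_0,x_1\in X(K)$ with the same map $\alpha$ lift to $K$-points of the twist of $V^\circ$ by $\alpha$. This twist is open in a vector space, with complement of codimension at least 2. So a general $K$-point is joined to both lifts by affine lines inside it. We may therefore assume that $x_0$ and $x_1$ are the images of 0 and 1 under a morphism $\A^1_K\to X$.

Choose a smooth projective model $Z$ of $K$ on which $v$ is a divisor $E$. Choose a dense open $Y\subseteq Z\setminus E$ such that the morphism extends to $Y\times\A^1$. Lemma \ref{functorial} lets us replace $\rho$ by a residue family on $(Z\times\proj^1,Y\times\A^1)$.

No other boundary divisor passes through a closed point of $\A^1_\kappa\subset E\times\proj^1$, where $\kappa=\C(E)$. So the component along $E\times\proj^1$ is unramified on $\A^1_\kappa$, and hence is a constant $\theta\in\Br(\kappa)$. Any $s\in H^3(K)$ with $\partial_vs=\theta$ serves as a local section at all points of $\A^1_\kappa$. Thus both values equal $\theta$.
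\end{proof}

We may now write $\rb(\alpha,v)$ for a quaternionic map $\alpha$. This is zero for $\alpha=0$, as one sees by taking $x\in X(\C)$.

\begin{lem}\label{monomial}
Let $\alpha$ be a quaternionic map over $\C(t_1,\dots,t_n)$, where $n\le5$, whose values are symbols with monomial entries. There is a class $s=\sum m_{ijk}\{t_i,t_j,t_k\}$ such that $\rb(\alpha,v)$ is the image of $\partial_vs$ for every $v$.
\end{lem}

\begin{proof}
The quaternion algebras define a $\PGL_2^S$-torsor over $Y=\Gm^n$. It lifts to $H$, because the obstruction consists of Brauer classes on $Y$ that vanish generically. Twisting $V$ gives a vector bundle on the affine variety $Y$. As $n<6$, a general section lies in the twist of $V^\circ$. So $\alpha$ comes from a morphism $Y\to X$.

By Lemma \ref{functorial}, we may replace $\rho$ by an element of $R(\proj^n,Y)$. Since $H^1(\proj^n,\sH^3)=0$, that element is $\partial s$ for some $s\in H^0(\Gm^n,\sH^3)$. Every such $s$ has the stated form.
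\end{proof}

For an $N$-pair over $\kappa$, put
\[
\res(\chi,\alpha):=\rb(\alpha_t,v_t)\in\Brb(\kappa),
\]
where $v_t$ is the $t$-adic valuation. This commutes with extensions of $\kappa$ by \eqref{basechange}. For $\omega=\sum u_i\wedge u_i'\in\wedge^2(U/N)$, write $\omega(\chi)=\sum(\chi(u_i),\chi(u_i'))$.

\begin{prop}\label{formula}
For each $N$ there are $\omega_N\in\wedge^2(U/N)$ and $w_N\in U$ such that, for all $N$-pairs,
\[
\res(\chi,\alpha)=\omega_N(\chi)+\alpha(w_N).
\]
\end{prop}

\begin{proof}
By Lemma \ref{generic}(3), it suffices to treat the pair over $\kappa_N$. Consider first $(\chi,0)$ over the subfield $\C(x_1,\dots,x_n)$. Lemma \ref{monomial} gives $\res(\chi,0)=\sum_{i<j}m_{ij}\{x_i,x_j\}$. Adjoining $\sqrt t$ kills the map $u\mapsto(t,\chi(u))$, so $2\res(\chi,0)=0$ by \eqref{basechange}. Hence $\res(\chi,0)=\omega_N(\chi)$ for some $\omega_N$.

Now let $\theta\in\Br(\kappa_N)$ represent $\res(\chi,\alpha)$. Over $\kappa_N'$ we have $\alpha=0$ and $\Brnr=0$, so $\theta-\omega_N(\chi)$ vanishes there. By Lemma \ref{generic}(2), it lies in $\alpha(U)$.
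\end{proof}

\begin{prop}\label{all}
The group $R(\Xb,X)$ is generated by $\bigoplus_i\Br(D_i)$ and the families $\partial f_P$. Moreover, $\partial f_U$ belongs to $\bigoplus_i\Br(D_i)$.
\end{prop}

\begin{proof}
Let $\rho\in R(\Xb,X)$. For $p,q,r\in\Hom(U,\F_2)$, consider over $\C(y,z)$ the homomorphisms $\chi(u)=y^{p(u)}z^{q(u)}$ and $\alpha(u)=r(u)(y,z)$. Then $\alpha_t$ is the map $\alpha_{p,q,r}$ of Example \ref{rank3}. Moreover, $(\chi,\alpha)$ is an $N$-pair in each of the following cases:
\begin{enumerate}
\item[(a)] $N=\ker p\cap\ker q$;
\item[(b)] $N\subseteq\ker p\cap\ker q$ and $r=0$;
\item[(c)] $N\subseteq\ker p$, $q=0$, and $r=p$.
\end{enumerate}
By Proposition \ref{formula}, $\res(\chi,\alpha)=m(p,q,r)\cdot(y,z)$ for some $m(p,q,r)\in\F_2$. In each of these cases,
\begin{equation}\label{m}
m(p,q,r)=\omega_N(p,q)+r(w_N).
\end{equation}

By Lemma \ref{monomial}, $\rb(\alpha_{p,q,r},v)=m(p,q,r)\cdot\partial_v(t,y,z)$ for \emph{all} $v$. Monomial changes of the variables $t,y,z$ preserve $(t,y,z)$, and they act on $(p,q,r)$ through the whole of $\GL_3(\F_2)$. So $m(p,q,r)$ depends only on the span of $p,q,r$. The function $m$ is additive in $\rho$. By Example \ref{rank3}, the function attached to $\partial f_P$ takes the value 1 exactly when $p,q,r$ span the dual of $P$.

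We now modify $\rho$ by the $\partial f_P$ to make $m$ zero. Case (b) with $N=0$ shows that $m(p,q,0)$ is an alternating bilinear form. For the line $\lambda$ with basis $u,u'$, the family $\partial f_\lambda$ gives the form $u\wedge u'$. So after subtracting some $\partial f_\lambda$, we may assume that $m$ vanishes on linearly dependent triples. Case (a) then shows that $m$ is linear in $r$. By symmetry, it is an alternating trilinear form. For $P$ with basis $u,u',u''$, the family $\partial f_P$ gives the form $u\wedge u'\wedge u''$. After subtracting some of these, we have $m=0$. Note that $m=0$ from the outset for $\rho=\partial f_U$.

It remains to show that $m=0$ implies $\rho\in\bigoplus\Br(D_i)$. Apply \eqref{m} to any $N$. Case (b) gives $\omega_N=0$, and case (c) gives $w_N\in N$. If $\dim U/N\le2$, then case (a) gives $w_N=0$. Hence $\res(\chi,\alpha)=0$ for every $N$-pair with $\chi$ injective on $U/N$; when $\dim U/N\ge3$, this is Lemma \ref{residue}(2). By Lemma \ref{local} and \eqref{basechange}, $\rb(\gamma,v)=0$ for every quaternionic map $\gamma$ and every $v$. Taking the generic point of $X$ and the valuation of $D_i$, we find that $\rho_{D_i}$ lies in $\Brnr(\C(D_i))=\Br(D_i)$.
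\end{proof}

\section{Failure of the class formula}

We keep the notation of \ref{X}, and cohomology of varieties is now singular cohomology. Write $\beta\colon H^n(-,\Q/\Z)\to H^{n+1}(-,\Z)_\tors$ for the Bockstein map. It is surjective, and its kernel is the image of $H^n(-,\Q)$. In the degrees we need, $X$ has the same cohomology as the topological classifying space $BH$.

\begin{lem}\label{pure}
The restriction map $H^5(\Xb,\Z)\to H^5(X,\Z)$ is zero.
\end{lem}

\begin{proof}
\emph{Step 1: generators for $H^5(BH,\Z)$.} We use the fibration $B\GL_2^S\to BH\to K(\mu,2)$. Each $u\in U$ gives a class in $H^2(K(\mu,2),\Z/2)$, and so one in $H^2(BH,\Z/2)$. The classes $\beta u$ make up $H^3(K(\mu,2),\Z)$. The group $H^5(K(\mu,2),\Z)\cong H^4(K(\mu,2),\Q/\Z)$ is the group of quadratic maps $\mu\to\Q/\Z$ \cite{EM}.

For $u\in S$, let $\varphi_u$ be the quadratic map that sends $\ell$ to $\frac14$ if $\ell(u)=1$ and to 0 otherwise. It corresponds to the Pontryagin square of $u$, and its polar form is $\frac12u\ot u$. The tensors $u\ot u$ span the symmetric tensors, and the $2\varphi_u$ are exactly the nonzero quadratic maps with zero polar form. So the $\varphi_u$ generate all quadratic maps.

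Let $\delta_u\in H^2(BH,\Z)$ be the first Chern class of the character $\det_u$. We claim that \emph{the image of $\varphi_u$ in $H^5(BH,\Z)$ is $\delta_u\cup\beta u$}. It suffices to check this on the $u$-th quotient $\GL_2/\mu_2=\PGL_2\times\Gm$ of $H$, where $u=w_2+\delta_u \bmod 2$. The Pontryagin square of this sum is that of $w_2$, plus $\delta_u^2+2w_2\delta_u$. Since $H^5(B\PGL_2,\Z)=0$, its Bockstein is $\delta_u\cup\beta w_2=\delta_u\cup\beta u$, as claimed.

In total degree 5, the Serre spectral sequence has only the terms $E_2^{5,0}$ and $E_2^{3,2}$. We conclude that every $x\in H^5(BH,\Z)$ can be written as
\[
x=\sum_{u\in S}\delta_u\cup\beta z_u\qquad(z_u\in U).
\]

\smallskip
\emph{Step 2: if $x$ extends to $\Xb$, then it vanishes on $BA$ for every homomorphism $A=\mu_2^2\times\Gm^k\to H$.} For large $n$, let $A$ act factorwise on $W=(\A^n\setminus0)^{k+2}$. The variety $Y=(V^\circ\times W)/A$ approximates $BA$ and maps to $X$. It is open in a sum of line bundles over $W/A$. Also, $(\A^n\setminus0)/\mu_2$ is open in a $\proj^1$-bundle over $\proj^{n-1}$. So $Y$ is open in a tower $Z$ of projective bundles, and $H^5(Z,\Z)=0$.

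Choose a resolution $\pi\colon Z_1\to Z$, an isomorphism over $Y$, on which the map to $\Xb$ is defined. Let $x_1\in H^5(Z_1,\Z)$ be the pullback of an extension of $x$. Then $x|_Y=(\pi_*x_1)|_Y=0$.

\smallskip
\emph{Step 3: such an $x$ is zero.} Let $\ell\in\mu$ be nonzero. Embedding $\SL_2$ diagonally in the factors with $\ell(u)=1$ gives a homomorphism $\PGL_2\to H$. Let $\tilde T\subset\GL_2^S$ be the torus of elements that are scalar in those factors and diagonal in the others. Then $T=\tilde T/\mu$ commutes with this $\PGL_2$. The pullback of $x$ to $B(\PGL_2\times T)$ is $c_1(\psi)\cup\beta w_2$, where $\psi$ is the character $\sum_u\ell(z_u)\det_u$ of $T$. The class $\beta w_2$ is nonzero on the Klein four-subgroup of $\PGL_2$. So Step 2 shows that $\psi$ is divisible by 2 in the character group of $T$.

If $\ell(u)=0$, then $\det_u$ is not divisible by 2 on the $u$-th factor of $\tilde T$, so $\ell(z_u)=0$. As this holds for all $\ell$, we get $z_u=d_uu$ with $d_u\in\{0,1\}$. Now $\psi/2$ is the sum of the scalar coordinates of the factors with $d_u\ell(u)=1$, and it must be trivial on $\mu$. That is, $\sum d_u\ell(u)u=0$ for all $\ell$, which means $\sum d_u\,u\ot u=0$.

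Thus $x$ is the image of the quadratic map $\sum d_u\varphi_u$, whose polar form is zero. That map is 0 or $2\varphi_u$ for some $u$, and $2\,\delta_u\cup\beta u=0$.
\end{proof}

\begin{prop}\label{gysin}
The Gysin map
\[
g\colon\bigoplus_iH^3(D_i,\Z)_\tors\longrightarrow H^5(\Xb,\Z)_\tors
\]
is surjective and not injective.
\end{prop}

\begin{proof}
We use two consequences of the coniveau spectral sequence \cite{BO}. First, $\Br(D_i)$ is the quotient of $H^2(D_i,\Q/\Z)$ by the divisor classes. So $\beta$ induces a surjection $\Br(D_i)\to H^3(D_i,\Z)_\tors$ with divisible kernel. Second, $H^1(\Xb,\sH^3)$ is the group of classes in $H^4(\Xb,\Q/\Z)$ that vanish on a dense open subset, modulo the image of $\CH^2(\Xb)\ot\Q/\Z$. So $\beta$ induces a map $H^1(\Xb,\sH^3)\to H^5(\Xb,\Z)_\tors$. Composing with \eqref{exact} gives
\[
h\colon R(\Xb,X)\longrightarrow H^5(\Xb,\Z)_\tors.
\]
The map $h$ kills every $\partial f_P$. On $\bigoplus\Br(D_i)$ it agrees with $g\beta$ up to sign.

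Let $x\in H^5(\Xb,\Z)_\tors$, say $x=\beta b$. By Lemma \ref{pure}, $b|_X$ comes from $H^4(X,\Q)=H^4(BH,\Q)$, which is spanned by classes of algebraic cycles. Subtracting rational multiples of their closures from $b$, we may assume that $b|_X=0$. By \eqref{exact}, $x$ lies in the image of $h$. By Proposition \ref{all}, it lies in the image of $g$.

Also by Proposition \ref{all}, $\partial f_U$ is a family $(\theta_i)$ with $\theta_i\in\Br(D_i)$. Then $(\beta\theta_i)$ lies in the kernel of $g$. Suppose that all the $\beta\theta_i$ are zero, so that each $\theta_i$ lies in a divisible subgroup of $\Br(D_i)$. Take $N=\{0,u_0\}$ with $u_0\neq0$, and let $(\chi,\alpha)$ be the pair over $\kappa_N$ from Lemma \ref{generic}. By Lemma \ref{single}, the residue of $f_U(\alpha_t)$ at $t=0$ lies in a divisible subgroup of $\Brnr(\kappa_N)$. That group is finite, because $\kappa_N$ is unirational by Lemma \ref{generic}(2). So the residue is zero. But it equals $\alpha(u_0)$ by Lemma \ref{residue}(1), and $\alpha$ is injective. This contradiction shows that $g$ is not injective.
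\end{proof}

\begin{para}\label{measure}
We recall Ekedahl's invariants from \cite{Ek1} and \cite{Ek2}. Write $\Lef=\{\A^1\}$, and let $\widehat{K}_0$ be the completion of $K_0(\mathrm{Var}_\C)[\Lef^{-1}]$ for the filtration by dimension. The Grothendieck ring of stacks maps to $\widehat K_0$. For each $j\in\Z$, there is a continuous homomorphism $\tau_j$ from the additive group of $\widehat K_0$ to the discrete group $\Q^\times$ such that
\[
\tau_j\bigl(\{Z\}\Lef^{-k}\bigr)=\bigl|H^{j+2k}(Z,\Z)_\tors\bigr|
\]
for $Z$ smooth and projective. It is trivial on classes of stacks of dimension less than $j/2$. It is also trivial on Laurent series in $\Lef^{-1}$ with integer coefficients.
\end{para}

\begin{thm}\label{main}
Let $G=\SL_2^{15}/\mu$ be the connected semisimple group defined in \ref{groups}. Then $\{BG\}\ne\{G\}^{-1}$ in the Grothendieck ring of algebraic stacks over $\C$. The two classes remain distinct in $\widehat K_0$.
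\end{thm}

\begin{proof}
Suppose that they agree in $\widehat K_0$. The Bruhat decomposition gives $\{G\}=(\Lef^3-\Lef)^{15}$. Since $H/G=\Gm^{15}$, the map $BG\to BH$ is a $\Gm^{15}$-torsor, so $\{BG\}=(\Lef-1)^{15}\{BH\}$. Hence $\{BH\}$ is a Laurent series in $\Lef^{-1}$ with integer coefficients.

Put $d=\dim X$. We have
\[
\Lef^{\dim V}\{BH\}=\{X\}+\{[(V\setminus V^\circ)/H]\},
\]
and the last stack has dimension at most $d-6$. Therefore $\tau_{2d-4}(\{X\})=1$.

On the other hand, $\{X\}$ is the alternating sum of the classes of the intersections of the $D_i$, starting with $\Xb$. An intersection of two or more components has dimension at most $d-2$, so it has no torsion in degree $2d-4$. By Poincar\'e duality and the universal coefficient theorem,
\[
\tau_{2d-4}(\{X\})
=\frac{|H^{2d-4}(\Xb,\Z)_\tors|}{\prod_i|H^{2d-4}(D_i,\Z)_\tors|}
=\frac{|H^5(\Xb,\Z)_\tors|}{\prod_i|H^3(D_i,\Z)_\tors|}.
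\]
This is less than 1 by Proposition \ref{gysin}, a contradiction.
\end{proof}

\begin{cor}\label{char0}
Over every field $k$ of characteristic zero, the split semisimple group $G=\SL_2^{15}/\mu$ satisfies $\{BG\}\ne\{G\}^{-1}$.
\end{cor}

\begin{proof}
An equality over $k$ would follow from finitely many of the defining relations of the Grothendieck ring. It would then hold over a finitely generated subfield of $k$, and such a field embeds in $\C$.
\end{proof}

\begin{rmk}
The invariant $f_U$ is nonzero by Lemmas \ref{generic} and \ref{residue}, yet it vanishes on all torsors that come from a finite abelian subgroup $A$ of $H$. Indeed, $A$ maps to a cyclic or Klein four-subgroup in each factor $\PGL_2$. So a versal $A$-torsor gives a linear map $\alpha\colon U\to\wedge^2\F_2^n\subset\Br(\C(t_1,\dots,t_n))$ with decomposable values. Its image either lies in $\wedge^2$ of a 3-dimensional subspace or has a common factor $a$. In the first case $\alpha$ is not injective, so $f_U(\alpha)=0$. In the second, write $\alpha(u)=(a,b(u))$ with $b$ a homomorphism. Then \eqref{fP} gives $f_U(\alpha)=\sum(a,b(u_0),b(u))$, where $u$ runs over representatives of the seven nonzero elements of $U/\F_2u_0$. These elements add up to zero, so again $f_U(\alpha)=0$.

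Our argument does not decide whether $BG$ is stably rational, nor whether the class formula holds for $\PGL_n$ or $\Spin_n$ in general.
\end{rmk}

\end{document}
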